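# Finiteness and uniqueness of relative equilibrium states for random diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castro and Froyland proved that a smooth skew product over a transitive Anosov base, with a fully supported ergodic base measure, has at most countably many ergodic hyperbolic measures of maximal relative entropy. They asked for finiteness when the fibre is a surface, and for a uniqueness criterion. We obtain both, over an arbitrary invertible ergodic base and for Hölder potentials. In particular, a random $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal relative entropy. Randomly kicked standard maps with large parameter have exactly one.

## 1. Introduction

### Setting

Let $\theta$ be an ergodic automorphism of a standard Borel probability space $(\Omega,\mathbb P)$, and let $M$ be a closed smooth manifold. Write $r>1$ as $r=m+\beta$, with $m\in\mathbb N$ and $0<\beta\le1$. Here $C^r$ means $C^m$ with $\beta$-Hölder $m$-th derivative. Put $\alpha=\min(r-1,1)$.

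A *random $C^r$ diffeomorphism* is a Borel family $(f_\omega)_{\omega\in\Omega}$ of diffeomorphisms of $M$ with $\sup_\omega\|f_\omega^{\pm1}\|_{C^r}<\infty$. It is $C^\infty$ if this holds for every $r$. Set
$$F(\omega,x)=(\theta\omega,f_\omega x),\qquad F^n(\omega,x)=(\theta^n\omega,f^n_\omega x),\qquad x_n=f^n_\omega x .$$

Let $\mathcal M$ be the set of $F$-invariant probabilities with marginal $\mathbb P$. For $\mu\in\mathcal M$, let $\mu_\omega$ be its fibre measures and $h(\mu)$ its entropy relative to the base. An ergodic $\mu$ is *hyperbolic* if none of its fibre Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$ vanishes.

A *potential* is a bounded Borel function $\phi(\omega,x)$ that is Hölder in $x$, uniformly in $\omega$. An *equilibrium state* is a measure attaining
$$P(\phi)=\sup_{\mu\in\mathcal M}\Big(h(\mu)+\int\phi\,d\mu\Big).$$
For $\phi=0$ these are the measures of maximal relative entropy, and we write $h_{\rm top}=P(0)$.

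### Previous results

To my knowledge, the best general result is that of Castro and Froyland [CF]. They assume that $\theta$ is a transitive Anosov diffeomorphism, that $\mathbb P$ has full support, and that $F$ is jointly $C^{1+\alpha}$. They prove that there are at most countably many ergodic hyperbolic measures of maximal relative entropy. For surface fibres with $h_{\rm top}>0$, hyperbolicity is automatic. They leave finiteness for surfaces, and a uniqueness criterion, as open problems.

Cohen [Co] proved uniqueness for non-elementary i.i.d. compositions of holomorphic automorphisms of a compact complex surface. The finiteness theorems for skew products in [MPV, DQ] concern absolute entropy, so the base measure is not prescribed.

When $\Omega$ is a point, much more is known. Countability is due to Sarig [Sa] and Ben Ovadia [BO]. Finiteness on surfaces and uniqueness in a homoclinic class are due to Buzzi, Crovisier and Sarig [BCS1]. Existence for $C^r$ surface maps with large entropy is due to Burguet [Bur]. See [BLT] for higher dimensions.

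### New results

**Theorem A.** *For every random $C^r$ diffeomorphism, $r>1$, and every potential, there are at most countably many ergodic hyperbolic equilibrium states.*

This contains the main theorem of [CF]. It needs no hyperbolicity, smoothness, topology or finite entropy on the base.

**Theorem B.** *Let $\dim M=2$ and $1<r\le\infty$. Suppose that*
$$P(\phi)>\sup_{\nu\in\mathcal M\text{ ergodic}}\Big(\int\phi\,d\nu+\frac{\lambda_1(\nu)^+}{r}\Big),\tag{1}$$
*or that the same holds with $-\lambda_2$ in place of $\lambda_1$. Then the set of ergodic equilibrium states is nonempty and finite.*

*In particular, ergodic measures of maximal relative entropy exist and are finite in number if $r=\infty$ and $h_{\rm top}>0$. The same is true for finite $r$ if*
$$h_{\rm top}>\frac{\min(\Gamma^+,\Gamma^-)}r,\qquad \Gamma^\pm=\lim_{n\to\infty}\frac1n\int\log\sup_x\|D_xf_\omega^{\pm n}\|\,d\mathbb P .$$

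Finiteness fails in fibre dimension at least three [CF]. For finite $r$, positive entropy alone does not give existence [Buz].

For $p=(\omega,x)$, let $E^s(p)$ and $E^u(p)$ be the spaces of vectors in $T_xM$ that are exponentially contracted in forward and in backward time, respectively. For two points in the fibre over $\omega$, write $x\to y$ if $\dim E^u(\omega,x)=\dim E^u(\omega,y)$ and there is a *connecting point* $q\in M$ such that:

- $q_n$ approaches $x_n$ exponentially as $n\to-\infty$, and approaches $y_n$ exponentially as $n\to+\infty$;
- no nonzero $v\in T_qM$ has $\sup_{n\in\mathbb Z}|Df^n_\omega v|<\infty$.

This expresses, in terms of orbits, that $W^u_\omega(x)$ meets $W^s_\omega(y)$ transversally. Call $\mu^0,\mu^1\in\mathcal M$ *homoclinically related* if the set $\{(\omega,x,y):x\to y\text{ and }y\to x\}$ has positive measure for the relative product
$$\mathbf m=\int\delta_\omega\times\mu^0_\omega\times\mu^1_\omega\,d\mathbb P .$$

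**Theorem C.** *In the setting of Theorem A, two ergodic hyperbolic equilibrium states of the same potential are equal if and only if they are homoclinically related.*

**Theorem D.** *There is an absolute constant $k_0$ with the following property. For every $k\ge k_0$, every base and every Borel $c:\Omega\to[0,1)$, the random standard map of $\mathbb T^2$,*
$$f_\omega(u,v)=(2u-v+k\cos2\pi u+c(\omega),\ u),$$
*has exactly one measure of maximal relative entropy.*

For smooth $c$ over the cat map, [CF] obtained countability. The deterministic case is Obata's theorem [Ob].

### Method and credit

No symbolic coding is used. Theorem C is proved by switching rarely between two orbits. This idea comes from the work of Petersen–Quas–Shin [PQS] and Allahbakhshi–Antonioli–Yoo [AAY] on shifts of finite type. We implement it with shadowing in the style of Katok [Ka].

For Theorem B we prove a random entropy inequality modelled on [BCS2, Bur], using Yomdin's method [Yo]. The passage from convergence of exponents to uniform Pesin blocks follows [BCS3]. Theorem D follows Obata's strategy of deriving homoclinic relations from large exponents. All these steps are proved below.

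### Standard facts

Besides classical ergodic theory and measurable selection, we use the following.

**(F1)** For ergodic $\nu\in\mathcal M$, $h(\nu)\le\sum_i\lambda_i^+$ [BB]. Applying this to $F$ and $F^{-1}$ on a surface, $h(\nu)>0$ implies $\lambda_2\le-h(\nu)$ and $\lambda_1\ge h(\nu)$.

**(F2)** Almost all ergodic components $\mu^p$ of $\mu\in\mathcal M$ lie in $\mathcal M$, and $h(\mu)=\int h(\mu^p)\,d\mu(p)$. For a finite partition $\mathcal Q$ of $M$, the quantity
$$-\tfrac1n\log\mu_\omega\{y:y_i\in\mathcal Q(x_i),\ 0\le i<n\}$$
converges $\mu$-a.e. to an invariant function that is at most $h(\mu^p)$ [Bo, KL].

**(F3)** For ergodic $\nu$, we have $h(\nu)=\lim_{\delta\to0}\liminf_n-\frac1n\log\nu_\omega(B_n^\omega(x,\delta))$ almost everywhere, where $B^\omega_n$ is the fibre Bowen ball [Zh].

**(F4)** $\mathcal M$ is sequentially compact for convergence against bounded measurable functions that are continuous on fibres. If $\mu_k\to\mu$ and a Borel set $O$ has open fibres, then $\mu(O)\le\liminf\mu_k(O)$ [Ar, Cr]. The same holds for the induced system on $\Omega\times\mathbb PTM$.

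**(F5)** Relative entropy is additive along a tower of factors (Abramov–Rokhlin). It is subadditive for joinings over the base, with equality for the relative product.

## 2. Pesin blocks and shadowing

Embed $M$ in some $\mathbb R^d$, and let $\pi$ be the nearest-point projection. Extend $f_\omega$ as $f_\omega\circ\pi$ near $M$, and to all of $\mathbb R^d$ with a fixed cutoff. The extensions are uniformly $C^r$, and they map a fixed neighbourhood of $M$ into $M$.

Let $C_f$ bound the $\alpha$-Hölder constants of their derivatives. For $p=(\omega,x)$ put $A(p)=D_xf_\omega$; this map vanishes on $(T_xM)^\perp$. Fix an integer $\Gamma\ge1$ with $\|Df_\omega^{\pm1}\|\le e^\Gamma$ on $TM$.

Given $\chi>0$, put
$$\kappa=\chi/2,\qquad\varepsilon=\alpha\chi/8,\qquad\vartheta=e^{-3\chi/4},\qquad\tau=(e^{-\kappa}-\vartheta)/4 .$$

Consider points $p$ with $T_xM=E^s(p)\oplus E^u(p)$. Let $U=U(p)$ be the projection of $\mathbb R^d$ onto $E^u$ along $E^s\oplus(T_xM)^\perp$, and let $S=I-U$. Define
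$$\|v\|_p=\sup_{k\ge0}e^{\chi k}\max\big(|Df^k_\omega Sv|,\ |Df_\omega^{-k}Uv|\big),\qquad \mathcal K(p)=\sup_{|v|=1}\|v\|_p .$$
Thus $|v|/2\le\|v\|_p\le\mathcal K(p)|v|$. The *Pesin blocks* are the Borel sets
$$\Lambda_K=\Lambda_{\chi,K}=\{p:\mathcal K(F^np)\le Ke^{\varepsilon|n|}\text{ for all }n\in\mathbb Z\}.$$
Let $X_N$ be the set where $\|Df_\omega^N|E^s\|$ and $\|(Df_\omega^N|E^u)^{-1}\|$ are both at most $e^{-2\chi N}$.

**Lemma 1.** *Given $\chi$, there is $\eta_0>0$ such that for every $N$ there is $K$ with the following property. If $\nu\in\mathcal M$ and $\nu(X_N)>1-\eta_0$, then $\nu(\Lambda_K)\ge1/2$.*

*Proof.* Choose $0<\zeta\le\chi/2$ with $\zeta(1+\Gamma/\chi)\le\varepsilon$. Put $\zeta'=\zeta/(2\Gamma+4\chi)$ and $\eta_0=\zeta'/4$. By the maximal ergodic inequality for $F^{\pm N}$, on a set of measure at least $1/2$ we have
$$\#\{|j|\le J:F^{jN}p\notin X_N\}\le2\zeta'(J+1)\quad\text{for all }J\ge0.$$
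Cut an orbit segment of such a point into blocks $[jN,(j+1)N]$ and at most $2N$ remaining steps. This gives, with $K_1=K_1(N,\chi,\Gamma)\ge1$,
$$\|Df^k|E^s(F^np)\|,\ \|Df^{-k}|E^u(F^np)\|\le K_1e^{-2\chi k+\zeta(|n|+k)} .$$

Take unit vectors $v^s\in E^s(F^np)$ and $v^u\in E^u(F^np)$, and let $k=\lceil(\log(2K_1)+\zeta|n|)/\chi\rceil$. Then $|Df^kv^s|\le1/2$ and $|Df^kv^u|\ge2$, so $|v^u-v^s|\ge e^{-\Gamma k}$. Hence the projections at $F^np$ have norm at most $K_2e^{\Gamma\zeta|n|/\chi}$, with $K_2=K_2(N,\chi,\Gamma)$. Take $K=K_1K_2$. ∎

The set $\bigcup_K\Lambda_K$ is invariant. So it has full measure for every ergodic measure with no exponent in $[-2\chi,2\chi]$.

A *split space* is $\mathbb R^d$ with complementary projections $S,U$ and a norm satisfying $\|v\|=\max(\|Sv\|,\|Uv\|)$. A linear map $B$ between split spaces is *hyperbolic* if the two projections $U$ have equal rank and
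$$\max(\|Uv\|,\|SBv\|)\le\vartheta\max(\|Sv\|,\|UBv\|)\quad\text{for all }v.\tag{2}$$
In that case $v\mapsto(Sv,UBv)$ is injective, hence bijective onto the product of the two ranges.

Let $V_p$ be the split space defined above at $p$. The map $A=A(p):V_p\to V_{Fp}$ is hyperbolic, because
$$\|SAv\|\le e^{-\chi}\|Sv\|,\qquad\|Uv\|\le e^{-\chi}\|UAv\|.\tag{3}$$
Moreover, for $y\in\mathbb R^d$ and any $p'$,
$$\|D_yf_\omega-A(p)\|_{V_{p'}\to V_{Fp}}\le2C_f\,\mathcal K(Fp)\,|y-x|^\alpha.\tag{4}$$

**Lemma 2.** *Let $B_n:V_n\to V_{n+1}$, $n\in\mathbb Z$, be hyperbolic, and let $\rho_n>0$ satisfy $e^{-\kappa}\le\rho_{n+1}/\rho_n\le e^\kappa$. Let $R_n:V_n\to V_{n+1}$ be $C^1$, with $\|R_n(0)\|\le\tau\rho_n$ and $\|DR_n\|\le\tau$ on the ball of radius $\rho_n$. Then there is a unique sequence with*
$$\|\xi_n\|\le\rho_n,\qquad\xi_{n+1}=B_n\xi_n+R_n(\xi_n).$$
*The linearised equation along it has no nonzero solution with $\|v_n\|=O(e^{\kappa|n|})$. Existence and uniqueness also hold on $n\ge0$, under the extra condition $S\xi_0=0$.*

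*Proof.* Given a sequence with $\|\xi_n\|\le\rho_n$, define $v_n$ by
$$Sv_n=S\xi_n,\qquad UB_nv_n=U(\xi_{n+1}-R_n(\xi_n)).$$
Define $\xi'$ by $U\xi'_n=Uv_n$ and $S\xi'_{n+1}=S(B_nv_n+R_n(\xi_n))$. On the half-line also put $S\xi'_0=0$.

By (2), both $U\xi_n'$ and $S\xi'_{n+1}$ have norm at most
$$(\vartheta+4\tau)\max(\rho_n,\rho_{n+1})\le\min(\rho_n,\rho_{n+1}).$$
In the same way, $\xi\mapsto\xi'$ has Lipschitz constant at most $e^\kappa(\vartheta+2\tau)<1$ for the norm $\sup_n\|\xi_n\|/\rho_n$. Its fixed points are exactly the solutions.

For the linearised equation, apply uniqueness to the linear remainders $DR_n(\xi_n)$, with radii $Ce^{\kappa|n|}$. ∎

To *shadow* a sequence $w_n\in M$ means to apply Lemma 2 with
$$R_n(\xi)=f_{\theta^n\omega}(w_n+\xi)-w_{n+1}-B_n\xi .$$
For small radii, the resulting two-sided orbit $w_n+\xi_n$ lies in $M$.

**Lemma 3.** *Each $\Lambda_K$ has a finite Borel partition into "cells" with the following properties.*

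*(a) If $(\omega,x)$ and $(\omega,x')$ lie in one cell, then $x\to x'$.*

*(b) Let $(\omega,x)$ lie in a cell, with $\dim E^u=1$. There is a smooth immersed curve $\gamma:[0,1]\to M$ such that, for each $p'=(\omega,x')$ in that cell, some $t\in(0,1)$ satisfies $|f^n_\omega\gamma(t)-x'_n|\le e^{-\kappa n}$ for all $n\ge1$, and the angle between $(f_\omega^n\gamma)'(t)$ and $E^u(F^np')$ tends to $0$.*

*Proof.* By Arzelà–Ascoli, the triples $(x,U(p),\|\cdot\|_p)$ with $p\in\Lambda_K$ form a totally bounded set, norms being compared on the Euclidean unit sphere. Choose finitely many cells on which these data vary by less than $\delta$.

Let $p=(\omega,x)$ and $p'=(\omega,x')$ lie in one cell. Replacing $V_{p'}$ by $V_p$ changes $\|Sv\|$ and $\|Uv\|$ by $O_K(\delta)\|v\|_{p'}$. Since $e^{-\chi}<\vartheta$, (3) shows that $A(p'):V_p\to V_{Fp'}$ is hyperbolic when $\delta$ is small.

Take $(w_n,V_n)=(x_n,V_{F^np})$ for $n\le0$, and $(x_n',V_{F^np'})$ for $n\ge1$. Take $B_n=A(F^np)$ for $n<0$, and $B_n=A(F^np')$ for $n\ge0$. Put $\rho_n=\rho e^{-\kappa|n|}$. We have $R_0(0)=O(\delta)$, and $R_n(0)=0$ for $n\neq0$. By (4) and $\alpha\kappa=4\varepsilon$, Lemma 2 applies if we choose first $\rho$ and then $\delta$ small.

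The shadowing orbit gives a connecting point. Indeed, a bounded tangent orbit has $\|v_n\|=O(e^{\varepsilon|n|})$, and so vanishes. This proves (a).

For (b), let $\gamma$ parametrise the image under $\pi$ of the segment $\{x+\xi:\xi\in E^u(p),\ |\xi|\le2\rho\}$. It is immersed for small $\rho$. The half-line version of Lemma 2 gives $t$ and the distance estimate.

Let $v_n$ solve the linearised equation with $0\ne v_0\in E^u(p)$. Put $\zeta_n=\|Sv_n\|/\|Uv_n\|$ and $\tau_n=\|DR_n(\xi_n)\|$. From (2) we get $\zeta_1\le(\vartheta+\tau)/(1-\tau)\le1$. From (3) we get inductively, for $n\ge1$,
$$\|Uv_{n+1}\|\ge\|Uv_n\|,\qquad \zeta_{n+1}\le e^{-\chi}\zeta_n+\tau_n\le1 .$$
By (4), $\tau_n=O(e^{-3\varepsilon n})$, so $\zeta_n=O(e^{-3\varepsilon n})$. Hence $|Sv_n|/|Uv_n|\le2Ke^{\varepsilon n}\zeta_n\to0$. ∎

Given $Z\subset\mathbb Z$, write $\langle n\rangle=\operatorname{dist}(n,Z)$. If $F^sp\in\Lambda_K$ for all $s\in Z$, then $\mathcal K(F^np)\le Ke^{\varepsilon\langle n\rangle}$.

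**Lemma 4.** *Given $\chi,K,K'$, there is $\delta_0>0$ with the following property. Let $Z\neq\emptyset$. Suppose that $F^s(\omega,x)\in\Lambda_K$ and $|x_s-y_s|\le\delta_0$ for all $s\in Z$, and that $|x_n-y_n|\le K'e^{-\kappa\langle n\rangle}$ for all $n$. Then $x=y$.*

*Proof.* Shadow the orbit $w_n=x_n$, using its own split spaces and derivatives, with $\rho_n=\rho e^{-\kappa\langle n\rangle/2}$. By (4), Lemma 2 applies for small $\rho=\rho(\chi,K)$. The unique solution is $0$.

On the other hand, $\|y_n-x_n\|\le KK'e^{(\varepsilon-\kappa)\langle n\rangle}\le\rho_n$ once $\langle n\rangle$ exceeds a constant. For the remaining $n$, we have $\|y_n-x_n\|\le\rho_n$ if $\delta_0$ is small. So $y_n-x_n$ is also a solution. ∎

**Lemma 5.** *Let $p^-=(\omega,x)$ and $p^+=(\omega,y)$ lie in $\Lambda_K$. Suppose $x\to y$, with a connecting point $q$ satisfying*
$$|q_{-n}-x_{-n}|,\ |q_n-y_n|\le Ke^{-\chi n}\qquad(n\ge0).\tag{5}$$
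*Then $D_{q_{-T}}f^{2T}_{\theta^{-T}\omega}:V_{F^{-T}p^-}\to V_{F^Tp^+}$ is hyperbolic for all large $T$.*

*Proof.* Use $V_{F^np^-}$ for $n<0$ and $V_{F^np^+}$ for $n\ge0$. By (3)–(5), there are numbers $\tau_n$, tending to $0$ as $|n|\to\infty$, such that solutions of $v_{n+1}=A(F^n(\omega,q))v_n$ satisfy, for $n\ne-1$,
$$\|Sv_{n+1}\|\le e^{-\chi}\|Sv_n\|+\tau_n\|v_n\|,\qquad\|Uv_n\|\le e^{-\chi}\|Uv_{n+1}\|+\tau_n\|v_n\|.\tag{6}$$

Suppose (2) fails along a sequence $T\to\infty$. Normalise the offending solutions so that $\max_{|n|\le T}\|v_n\|=1$. Iterating (6) gives $\|Sv_T\|\to0$ and $\|Uv_{-T}\|\to0$. The failure of (2) then gives $\|v_{\pm T}\|\to0$.

So the maximum is attained at an interior index $n$. By (6), either $n\in\{-1,0\}$ or $1\le e^{-\chi}+\max(\tau_{n-1},\tau_n)$. Hence $n$ stays bounded. A diagonal limit is a nonzero bounded solution on $\mathbb Z$. It is tangent to $M$, because $A$ takes values in $TM$. This contradicts the definition of $q$. ∎

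## 3. Proofs of Theorems C and A

### Proof of Theorem C

An ergodic hyperbolic measure gives positive mass to some cell. By Lemma 3(a), it is related to itself.

Conversely, suppose that $\mu^0\ne\mu^1$ are related ergodic hyperbolic equilibrium states. We construct a measure $\nu$ with $h(\nu)+\int\phi\,d\nu>P(\phi)$.

**Step 1: uniform connections.** Being a connecting point is a Borel condition. By the Jankov–von Neumann theorem, connecting points in both directions can be chosen as Borel functions on a set of positive $\mathbf m$-measure.

Take $\chi$ small and $K$ large. We obtain a Borel set $E$ of triples $(\omega,x^0,x^1)$, with $\mathbf m(E)>0$, on which both points lie in $\Lambda_K$ and both connections satisfy (5). Every later shrinking of $E$ keeps its measure positive.

After shrinking $E$, fix $T\ge1$ such that the conclusion of Lemma 5 holds at $T$ for both connections, and
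$$2C_fKe^{\varepsilon(n+1)}(2Ke^{-\kappa n})^\alpha\le\tau\qquad(n\ge T).\tag{7}$$

**Step 2: gluing.** For $t\in(\mathbb Z/2)^{\mathbb Z}$ let $Z=\{s:t_s\ne t_{s-1}\}$. Call $(\omega,x^0,x^1,t)$ *admissible* if $(\theta^s\omega,x^0_s,x^1_s)\in E$ for all $s\in Z$, and distinct points of $Z$ are at least $G$ apart.

We claim that for a large integer $G$ there are a constant $K_0$ and an equivariant Borel map $z=z(\omega,x^0,x^1,t)\in M$, defined on admissible data, such that
$$|z_n-x_n^{t_n}|\le K_0e^{-\kappa\langle n\rangle}\qquad(n\in\mathbb Z).\tag{8}$$

If $Z=\emptyset$, put $z=x^{t_0}$. Otherwise, for each $s\in Z$, take the chosen connecting orbit from $x^{t_{s-1}}$ to $x^{t_s}$, centred at time $s$. Let $w_n$ follow the connecting orbit of the nearest $s\in Z$, with ties going to the left. Then $|w_n-x^{t_n}_n|\le Ke^{-\chi\langle n\rangle}$.

Let $G>4T$, and keep only the indices with $\langle n\rangle\ge T$. Treat each passage from $s-T$ to $s+T$ as a single step, with map $f^{2T}$. Use the split spaces at $(\theta^n\omega,x_n^{t_n})$ and the radii $\rho_n=\rho e^{-\kappa\langle n\rangle}$, where $2\rho\le K$. We check the hypotheses of Lemma 2.

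- On a step from $s-T$ to $s+T$, let $B$ be the hyperbolic map of Lemma 5. The remainder vanishes at $0$, and its derivative is $O_{K,T}(\rho^\alpha)$. Fix $\rho$ so small that this is at most $\tau$.
- On any other step, let $B_n=A(\theta^n\omega,x^{t_n}_n)$. Then $\|DR_n\|\le\tau$ by (4) and (7). Also $R_n(0)=0$ unless the nearest point of $Z$ changes. In that case $\langle n\rangle\ge G/2-1$, so for large $G$,
$$\|R_n(0)\|\le2K^2e^{\varepsilon(\langle n\rangle+1)-\chi(\langle n\rangle-1)}\le\tau\rho_n .$$

Lemma 2 gives an orbit satisfying (8) at the retained indices. Enlarging $K_0$ covers the others, since $M$ is bounded. Uniqueness gives equivariance, and the contraction iteration gives measurability. This proves the claim.

**Step 3: two further restrictions on $E$.** Shrinking $E$ does not affect $G$ or $K_0$. First arrange that the projection of $E$ to $M^2$ has diameter at most the $\delta_0$ of Lemma 4, with $K'=2K_0$.

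Since $\mu^0\ne\mu^1$, there is a bounded Borel function $\psi$, uniformly Lipschitz in $x$, with $\int\psi\,d\mu^0<0<\int\psi\,d\mu^1$. Put $C_1=4K_0\operatorname{Lip}(\psi)/(1-e^{-\kappa})$. By Birkhoff's theorem we can shrink $E$ and fix $W_0$ with the following property. On $E$, for every $w\ge W_0$, the Birkhoff sums of $\psi$ over $[-w,0)$ and over $[0,w)$ are less than $-C_1$ along $x^0$, and greater than $C_1$ along $x^1$.

**Step 4: random switching.** Let $\delta>0$ be small. All $O(\cdot)$ constants below are independent of $\delta$.

Sample $(\omega,x^0,x^1)$ from $\mathbf m$, and independently a uniform $i\in\mathbb Z/G$. Call $n$ *eligible* if $i+n\equiv0\pmod G$ and $(\theta^n\omega,x_n^0,x_n^1)\in E$. Put each eligible $n$ in $Z$ independently with probability $\delta$. Let $t$ be uniform among the two sequences whose set of changes is $Z$.

This defines a measure-preserving system $Y$ with coordinates $(\omega,x^0,x^1,i,t)$. Put $\sigma_n=1_Z(n)$ and $c=\mathbf m(E)/G>0$. Then $\Pr(\sigma_0=1)=c\delta$. Given $(\omega,x^0,x^1,i)$, the $\sigma_n$ are independent. So (F5) gives
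$$h(Y\mid\Omega)\ge h(\mu^0)+h(\mu^1)+c\delta\log(1/\delta).\tag{9}$$

For $j=0,1$ let $z^j=z(\omega,x^0,x^1,t+j)$, and let $\nu^j\in\mathcal M$ be the law of $(\omega,z^j)$. By (8) and Hölder continuity, there is $\kappa'>0$ with
$$\Big|\sum_j\phi(\omega,z^j)-\sum_j\phi(\omega,x^j)\Big|\le C\sum_{s\in Z}e^{-\kappa'|s|}.$$
Taking expectations,
$$\sum_j\int\phi\,d\nu^j=\sum_j\int\phi\,d\mu^j+O(\delta).\tag{10}$$

The data $(\omega,z^0,z^1,t)$ determine $(x^0,x^1)$. This is clear when $Z=\emptyset$. Otherwise, (8) and Step 3 show that two candidates for $x^j$ satisfy the hypotheses of Lemma 4.

Hence the finite partition given by $(i,t_0)$ generates $Y$ relative to the factor $(\omega,z^0,z^1)$. Its name over $[0,n]$ is determined by $i,t_0,\sigma_1,\dots,\sigma_n$. So (F5) gives
$$h(Y\mid\Omega)\le h(\nu^0)+h(\nu^1)+H(\sigma_0\mid\omega,z^0).\tag{11}$$

**Step 5: detecting switches.** Put $W=\lfloor\delta^{-1/2}\rfloor$. Let $\mathcal D^+$ be the event that
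$$\sum_{-w\le n<0}\psi(F^n(\omega,z^0))<0<\sum_{0\le n<w}\psi(F^n(\omega,z^0))\quad\text{for all }W_0\le w\le W.$$
Define $\mathcal D^-$ by reversing both inequalities, and let $\mathcal D=\mathcal D^+\cup\mathcal D^-$.

The event $\mathcal D^+$ cannot occur at two times $n<n'$ with $W_0\le n'-n\le W$, since the sum over $[n,n')$ would have both signs. So it occurs at most $W_0$ times in any window of length $W$. The same holds for $\mathcal D^-$. By stationarity,
$$\Pr(\mathcal D)\le2W_0/W=O(\sqrt\delta).$$

If $Z\cap[-W,W]=\{0\}$, then $\mathcal D$ occurs, by (8) and Step 3. Therefore
$$\Pr(\sigma_0=1,\ \mathcal D^c)\le2W\delta^2\le2\delta^{3/2}.$$

Conditional entropy is at most the expected logarithmic loss of any predictor. Predict $\sigma_0=1$ with probability $\sqrt\delta$ on $\mathcal D$, and with probability $\delta$ off $\mathcal D$. This gives
$$\begin{aligned}H(\sigma_0\mid\omega,z^0)&\le\tfrac12c\delta\log\tfrac1\delta+2\delta^{3/2}\log\tfrac1\delta+2\sqrt\delta\,\Pr(\mathcal D)+2\delta\\&=\tfrac12c\delta\log\tfrac1\delta+O(\delta).\end{aligned}$$
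Combining this with (9)–(11),
$$\sum_{j=0}^1\Big(h(\nu^j)+\int\phi\,d\nu^j\Big)\ge2P(\phi)+\tfrac12c\delta\log\tfrac1\delta-O(\delta).$$
The pressure is finite by (F1). For small $\delta$ the right side exceeds $2P(\phi)$, a contradiction. ∎

### Proof of Theorem A

Fix a cell $\mathcal C$ of $\Lambda_{\chi,K}$. By Lemma 3(a) and Theorem C, the sets $\{\omega:\mu_\omega(\mathcal C_\omega)>0\}$ are pairwise disjoint modulo $\mathbb P$ as $\mu$ ranges over the ergodic hyperbolic equilibrium states. So $\sum_\mu\mu(\mathcal C)\le1$. Summing over the cells,
$$\sum_\mu\mu(\Lambda_{\chi,K})<\infty.\tag{12}$$
Each such $\mu$ gives positive mass to some $\Lambda_{1/j,K}$ with $j,K\in\mathbb N$. Hence there are at most countably many. ∎

## 4. An entropy inequality on surfaces

In this section $\dim M=2$ and $r<\infty$. Let $\hat F$ be the induced map on $\Omega\times\mathbb PTM$. For $\hat p=(\omega,x,[v])$ lying over $p=(\omega,x)$, put
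$$a^n(\hat p)=\log\frac{|D_xf^n_\omega v|}{|v|},\qquad b^n(\hat p)=\log^+\|D_xf_\omega^n\|,\qquad\lambda(\hat p)=\lim_n\frac{a^n(\hat p)}n .$$
For any invariant measure, $\lambda\in\{\lambda_1,\lambda_2\}$ almost everywhere. If $\nu$ is ergodic with $\lambda_2<0<\lambda_1$, let $\nu^u$ and $\nu^s$ be its lifts by $E^u$ and $E^s$.

**Proposition 6.** *Let $\mu_k\in\mathcal M$ be ergodic with $\lambda_2(\mu_k)<0<\lambda_1(\mu_k)$. Suppose that $\mu_k^u\to\hat\mu$, and let $\mu$ be the projection of $\hat\mu$. Then*
$$\limsup_kh(\mu_k)\le\int\Phi\,d\hat\mu,\qquad\Phi(\hat p)=\max\Big\{\frac{\lambda_1(p)^+}r,\ h(\mu^p)\,1_{\{\lambda(\hat p)>0\}}\Big\}.$$

We subdivide a curve under iteration and bound the number of pieces in terms of a cost function. Time is cut into *steps* of length $N$, and $L$ steps form a *block*. Constants $C,C_0$ depend only on $r,d,\Gamma$.

### 4.1. One step

Fix a scale $\rho>0$. A $C^r$ curve $\gamma$ in $M$ is *small* on an interval $J$ if
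$$|J|\sup_J|\gamma'|\le\rho\qquad\text{and}\qquad|J|^r\,[\gamma^{(m)}]_{\beta,J}\le\rho,$$
where $[\cdot]_{\beta,J}$ is the $\beta$-Hölder seminorm on $J$. Smallness passes to subintervals.

Dyadic intervals are taken half-open. Let $g=f^N_\omega$, and let $\gamma$ be small on a dyadic interval $J$. The *children* of $J$ are the maximal dyadic subintervals on which $g\circ\gamma$ is small. They partition $J$.

**Lemma 7.** *For each $N$ there is $\rho>0$, independent of $\omega$, with the following property. Rescale $J$ to $[0,1)$ and put $\Psi=\rho^{-1}g\circ\gamma$. Suppose that $\log^+\|D_xg\|\le b\le\Gamma N$ for some $x\in\gamma(J)$. Then:*

*(a) The child containing $t$ has length at least $C^{-1}\min(e^{-b/(1+\alpha)},|\Psi'(t)|^{-1})$. All children have length at least $C^{-1}e^{-b}$.*

*(b) For $a\ge0$, at most $CNe^{\max(a,b/r)}$ children contain a point with $|\Psi'|\le e^a$.*

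*(c) If $w\ge0$ and $\operatorname{diam}Q\le\rho$, at most $Ce^{Cw}$ children contain a point $t$ with $|\Psi'(t)|\ge e^{b-w}$ and $g\gamma(t)\in Q$.*

*Proof.* Comparison with a Taylor polynomial gives $\|\gamma'\|_{C^{m-1,\beta}}\le C\rho$. By the chain rule, $Dg\circ\gamma-D_xg$ has $C^{m-1,\beta}$ norm $O_N(\rho^\alpha)$, uniformly in $\omega$. Hence, for small $\rho$,
$$\|\Psi'\|_{C^{m-1,\beta}}\le Ce^b.\tag{13}$$
In particular, the $\alpha$-Hölder constant of $\Psi'$ is at most $Ce^b$.

(a) By (13), $g\circ\gamma$ is small on any interval of length $\ell\le1$ that contains $t$ and satisfies $\ell|\Psi'(t)|+Ce^b\ell^{1+\alpha}\le1$. Here we used $r\ge1+\alpha$. This gives the first assertion. The second follows from $|\Psi'|\le Ce^b$.

(b) Let $\ell$ be the largest dyadic length with $\ell\le e^{-a}$ and $Ce^b\ell^r\le1$. There are at most $8/\ell$ children longer than $\ell/8$.

On a dyadic interval of length $\ell$, the function $\Psi'$ is within $1/\ell$ of a polynomial $\Pi$ of degree at most $m-1$. Consider a child inside this interval, of length at most $\ell/8$, containing a point with $|\Psi'|\le e^a$. At that point $|\Pi|\le2/\ell$. The dyadic interval of twice its length containing it cannot lie in $\{|\Pi|\le2/\ell\}$, because $g\circ\gamma$ would then be small there.

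So $|\Pi|^2$ is nonconstant, and that doubled interval contains one of the at most $2m$ solutions of $|\Pi|^2=4/\ell^2$. By (a), only $CN$ lengths occur. The total count is therefore at most $CN/\ell$.

(c) Cut $[0,1)$ into at most $Ce^{w/\alpha}$ intervals on which $\Psi'$ oscillates by at most $e^{b-w}/2$. Suppose one of them contains a relevant point $t$. On it, the component of $\Psi$ in the direction of $\Psi'(t)$ has derivative at least $e^{b-w}/2$. So all its relevant points lie in an interval of length $2e^{w-b}$. By (a), this meets at most $Ce^w$ children. ∎

### 4.2. One block

Fix $0<\eta\le\alpha/8$. Choose $N$ large in terms of $\eta$ and $\hat\mu$, and then $\rho$ from Lemma 7. Choose a finite partition $\mathcal Q$ of $M$ of diameter at most $\rho$, with $\mu(\Omega\times\partial\mathcal Q)=0$. Finally choose $L\ge\eta^{-2}$ large.

For a point $\hat p$ and $0\le j<L$, write $a_j=a^N(\hat F^{jN}\hat p)$ and $b_j=b^N(\hat F^{jN}\hat p)$. Call step $j$ *regular* if
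$$b_j>\eta N\qquad\text{and}\qquad a_j>b_j-\eta^2N .$$
For $0\le l\le L$ put
$$I_l(p)=-\log\mu_\omega\{y:y_n\in\mathcal Q(x_n)\text{ for }lN\le n\le LN\}.$$
Define
$$c_1=\frac1{NL}\sum_{j<L}\max\Big(a_j,\frac{b_j}r\Big),\qquad c_2=\frac1{NL}\max_{0\le l\le L}\Big(\sum_{j<l}\frac{b_j}r+I_l\Big),$$
except that $c_2=\infty$ if more than $\eta^2L$ steps are irregular. The *cost* is $c=\min(c_1,c_2)\in[0,\Gamma]$.

Let $\gamma$ be an immersed curve in the fibre over $\omega$, small on $J$. Taking children repeatedly gives, for each $t\in J$, intervals $J=J_0\supset J_1(t)\supset J_2(t)\supset\cdots$ containing $t$. The curve $\gamma_j=f_\omega^{jN}\gamma$ is small on $J_j(t)$. Put $\hat p(t)=(\omega,\gamma(t),[\gamma'(t)])$.

**Lemma 8.** *For $s\ge0$, there are at most $e^{(s+C\eta)NL}$ intervals $J_L(t)$ with $c(\hat p(t))\le s$.*

*Proof.* Since $N$ is large, factors of the form $(CN)^{CL}$ are at most $e^{\eta NL}$.

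Put $u_j=-\log(|J_j(t)|\,|\gamma_j'(t)|/\rho)\ge0$. At step $j$, the speed in Lemma 7 is $|\Psi'|=e^{a_j-u_j}$.

*Points with $c_1\le s$.* Fix the integers $\lceil a_j^+\rceil$ and $\lceil b_j\rceil$, in at most $(CN)^{2L}$ ways. Multiplying the bounds of Lemma 7(b) over the steps gives at most $(CN)^Le^{sNL}$ intervals for each choice.

*Points with $c_2\le s$.* Let $l$ be the first $j<L$ with $u_j<a_j$, or $l=L$ if there is none. Lemma 7(a) gives
$$u_{j+1}\le C_0+\max\Big(0,\ u_j-a_j+\frac{b_j}{1+\alpha}\Big).$$
For large $N$, this implies $u_{j+1}\le u_j+3\Gamma N$ at every step. At a regular step we have $a_j-b_j/(1+\alpha)\ge3\alpha\eta N/8$, and so
$$u_{j+1}\le\max(C_0,\ u_j-\alpha\eta N/4).$$

If $l<L$, follow the quantity $\max(u_j,C_0)$ from $j=l$, where it is at most $\Gamma N$. It increases only at irregular steps, by a total of at most $3\Gamma N\eta^2L$. It drops by at least $\alpha\eta N/4$ at each regular step with $u_{j+1}>C_0$. Hence there are at most $C\eta L$ steps of the latter kind.

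Call $j\in[l,L)$ *exceptional* if it is irregular or $u_j>C_0$. It follows that at most $C\eta L$ steps are exceptional.

Fix $l$, the integers $\lceil b_j\rceil$ and the set of exceptional steps, in at most $(CN)^L$ ways. Put $B=\sum_{j<l}\lceil b_j\rceil/r$. Since $c_2\le s$, the $\mathcal Q$-itinerary over $[lN,LN]$ defines a set of $\mu_\omega$-measure at least $e^{-sNL+B-L}$. Distinct itineraries define disjoint sets, so at most $e^{sNL-B+L}$ of them occur. Fix one. The number of possible children at step $j$ is then at most:

- $CNe^{\lceil b_j\rceil/r}$ for $j<l$, by Lemma 7(b) with $a=0$;
- $Ce^{\Gamma N}$ at an exceptional step, by Lemma 7(a);
- $Ce^{C\eta^2N}$ at any other step, by Lemma 7(c) with $w=\eta^2N+C_0+1$.

Multiplying all these bounds, the factors $e^{\pm B}$ cancel, and the lemma follows. ∎

**Lemma 9.** *If $N$ and then $L$ are large enough, $\int c\,d\hat\mu\le\int\Phi\,d\hat\mu+C\eta$.*

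*Proof.* We first show that $\lambda_2\le0$ holds $\mu$-a.e. Let $O$ be the set of $p$ such that, for some $n\ge1$,
$$\limsup_{J\to\infty}\frac1J\sum_{j<J}\log\|Df^{-n}(F^{-jn}p)\|<0 .$$
For $p\in O$, these sums are at most $C'-2\zeta J$ for all $J\ge0$, with some $C',\zeta>0$. The function $\log\|Df^{-n}\|$ is uniformly continuous on fibres, so it oscillates by less than $\zeta$ on Riemannian balls of some radius $\delta$. By induction, the ball of radius $\delta e^{-C'}$ about $x$ is mapped by $f_\omega^{-Jn}$ into the ball of radius $\delta e^{-\zeta J}$ about $x_{-Jn}$. So this ball lies in the fibre of $O$, and $O$ has open fibres.

Since $\lambda_2(\mu_k)<0$, we have $\mu_k(O)=0$. By (F4), $\mu(O)=0$. On the other hand, $\frac1n\log\|Df^{-n}\|\to-\lambda_2$ in $L^1(\mu)$. The limiting Birkhoff averages of these functions under $F^{-n}$ therefore also converge to $-\lambda_2$ in $L^1(\mu)$. So $O$ contains almost every point with $\lambda_2>0$, and the assertion follows.

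Let $\Delta=|a^N/N-\lambda|+|b^N/N-\lambda_1^+|$. Choose $N$ with $\int\Delta\,d\hat\mu\le\eta^5$. By Markov's inequality, outside a set of measure $\eta$,
$$\frac1L\sum_{j<L}\Delta(\hat F^{jN}\hat p)\le\eta^4.\tag{14}$$
For large $L$, outside another set of measure $\eta$,
$$I_l\le(L-l)N\,h(\mu^p)+\eta NL\qquad\text{for all }0\le l\le L.\tag{15}$$
Indeed, for a fixed $u\in[0,1]$, (F2) and invariance show that $I_{\lfloor uL\rfloor}/(NL)$ converges in probability to a limit at most $(1-u)h(\mu^p)$. A finite grid of values of $u$ suffices, because $I_l$ is nonincreasing in $l$ and $h\le2\Gamma$.

Suppose (14) and (15) hold. If $\lambda\le2\eta$, then $c_1\le\lambda_1^+/r+3\eta$.

If $\lambda>2\eta$, then $\lambda=\lambda_1$, because $\lambda_2\le0$. Every step with $\Delta<\eta^2$ is then regular, so at most $\eta^2L$ steps are irregular. Thus
$$c_2\le\max_l\Big(\frac lL\cdot\frac{\lambda_1}r+\Big(1-\frac lL\Big)h(\mu^p)\Big)+2\eta=\Phi+2\eta .$$
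On the discarded sets use $c\le\Gamma$. ∎

### 4.3. Proof of Proposition 6

Regularity of a step is an open condition on fibres. Each $I_l$ is locally constant on the fibre at points whose orbit avoids $\partial\mathcal Q$. So $c$ is upper semicontinuous on the fibre at $\hat\mu$-almost every point.

Consequently the functions $\sup_{\hat y}\big(c(\omega,\hat y)-j\operatorname{dist}(\hat x,\hat y)\big)$ decrease to $c$ almost everywhere as $j\to\infty$. They are measurable in $\omega$ for the completion of $\mathbb P$. Choose one of them, $\tilde c$, such that
$$c\le\tilde c\le\Gamma,\qquad\int\tilde c\,d\hat\mu\le\int c\,d\hat\mu+\eta .$$
It is uniformly Lipschitz on fibres. We claim that every ergodic $\nu\in\mathcal M$ with $\lambda_2<0<\lambda_1$ satisfies
$$h(\nu)\le\bar c+C\eta,\qquad\text{where }\bar c=\int\tilde c\,d\nu^u.\tag{16}$$

On a set of positive $\nu$-measure, the limiting Birkhoff average of $\tilde c$ along the $\hat F^{NL}$-orbit of $(p,E^u(p))$ is at most $\bar c$. So we can choose $\omega$ and $Y\subset M$, with $\nu_\omega(Y)>0$, such that the points of $\{\omega\}\times Y$ have this property, satisfy (F3), and lie in one cell.

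Lemma 3(b) gives a curve $\gamma$ and parameters $t(x)$ for $x\in Y$. The orbit of $\hat p(t(x))$ is asymptotic to that of $(\omega,x,E^u)$. Hence every $x\in Y$ belongs, for all large $n$, to
$$Y_n=\Big\{x\in Y:\sum_{i<n}\tilde c\big(\hat F^{iNL}\hat p(t(x))\big)\le n(\bar c+\eta)\Big\}.$$

Cut $[0,1)$ into finitely many dyadic intervals on which $\gamma$ is small. Round each of the $n$ summands up to a multiple of $\eta$. This produces at most $(\Gamma/\eta+2)^n\le e^{\eta NLn}$ sequences. For each sequence, apply Lemma 8 successively to the $n$ blocks. We find that $t(Y_n)$ is covered by $O(e^{(\bar c+C\eta)NLn})$ intervals on which all the curves $\gamma_j$, $j\le nL$, are small.

Fix $\delta>0$. Split each interval into a number of pieces independent of $n$, so that the images of each piece under $f^i_\omega\gamma$, $i\le nNL$, have diameter less than $\delta/3$. We have $|f_\omega^i\gamma(t(x))-x_i|<\delta/3$ after a bounded initial time. A fixed fine partition of $M$ handles the initial times. So $Y_n$ is covered by $O(e^{(\bar c+C\eta)NLn})$ sets, each contained in the Bowen ball $B^\omega_{nNL}(x,\delta)$ about any of its points.

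With this same $C$, the points of $Y_n$ whose Bowen ball has measure less than $e^{-(\bar c+(C+1)\eta)NLn}$ form a set of outer measure $O(e^{-\eta NLn})$. The Borel–Cantelli lemma and (F3) now give (16).

Apply (16) to $\mu_k$ and let $k\to\infty$. By (F4) and Lemma 9,
$$\limsup_k h(\mu_k)\le\int\Phi\,d\hat\mu+C\eta .$$
Since $\eta$ is arbitrary, the proposition follows. ∎

## 5. Proof of Theorem B

Replacing $F$ by $F^{-1}$ if necessary, assume (1). Since $\lambda_1\le\Gamma$, we may take $r$ finite. Let $\Delta_0>0$ be the difference between the two sides of (1), and write $P=P(\phi)$.

Let $\mu_k$ be any sequence of ergodic measures with $h(\mu_k)+\int\phi\,d\mu_k\to P$. Such sequences exist by (F2). Eventually $h(\mu_k)\ge\Delta_0/2$, so $\lambda_2(\mu_k)<0<\lambda_1(\mu_k)$ by (F1). Pass to a subsequence with $\mu_k^u\to\hat\mu$ and $\mu_k^s\to\check\mu$. Both limits project to the same measure $\mu$.

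**Existence.** Put $\bar\phi(p)=\int\phi\,d\mu^p$. Proposition 6 gives
$$P\le\int(\Phi+\bar\phi)\,d\hat\mu .$$
Almost everywhere we have $\lambda_1^+/r+\bar\phi\le P-\Delta_0$ and $h(\mu^p)+\bar\phi\le P$. It follows that, $\hat\mu$-almost everywhere,
$$\lambda>0\qquad\text{and}\qquad h(\mu^p)+\bar\phi(p)=P .$$
So almost every ergodic component of $\mu$ is an equilibrium state.

**A common Pesin block.** These components have entropy at least $\Delta_0$. By (F1), $\lambda_1\ge\Delta_0$ and $\lambda_2\le-\Delta_0$ almost everywhere. Hence $\lambda=\lambda_1$ holds $\hat\mu$-a.e., and
$$\lambda_1(\mu_k)=\int a^1\,d\mu_k^u\longrightarrow\int a^1\,d\hat\mu=\int\lambda_1\,d\mu .$$
The integral of $\lambda_1+\lambda_2$ equals that of the logarithm of the fibre Jacobian, so it also converges. Therefore
$$\int\lambda\,d\check\mu=\int a^1\,d\check\mu=\lim_k\lambda_2(\mu_k)=\int\lambda_2\,d\mu .$$
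Since $\lambda\ge\lambda_2$, we conclude that $\lambda=\lambda_2$ holds $\check\mu$-a.e.

Take $\chi=\Delta_0/3$, and take $\eta_0$ from Lemma 1. Choose $N$ such that
$$\hat\mu(a^N>2\chi N)>1-\eta_0/2,\qquad\check\mu(a^N<-2\chi N)>1-\eta_0/2 .$$
These two sets have open fibres. By (F4), $\mu_k(X_N)>1-\eta_0$ for all large $k$ in the subsequence. Lemma 1 gives a single $K$ with $\mu_k(\Lambda_{\chi,K})\ge1/2$ for all these $k$.

**Finiteness.** If there were infinitely many ergodic equilibrium states, we could take the $\mu_k$ to be distinct ones. This would contradict (12).

The statements for $\phi=0$ follow from $\lambda_1^+\le\Gamma^+$ and $(-\lambda_2)^+\le\Gamma^-$. ∎

## 6. Proof of Theorem D

We work in flat coordinates, so the split spaces are copies of $\mathbb R^2$. All constants are absolute, and $k$ is large.

Put $g(t)=2t+k\cos2\pi t$ and $c_n=c(\theta^n\omega)$. Orbits are sequences $x_n=(t_n,t_{n-1})$ satisfying
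$$g(t_n)+c_n-t_{n+1}-t_{n-1}\equiv0\pmod 1.\tag{17}$$
We have $Df(v_1,v_2)=(g'v_1-v_2,\ v_1)$. Thus $\det Df=1$, $\|Df^{\pm1}\|\le7k$ and $|g''|\le40k$.

**Entropy.** On $I=[1/8,3/8]$ we have $|g'|\ge4k$ and $g(I)\supset[-k/2,k/2]$. For any integers $j_n$ with $|j_n|\le k/4$, the map
$$(t_n)\mapsto\big((g|_I)^{-1}(t_{n+1}+t_{n-1}-c_n+j_n)\big)$$
is a contraction of $I^{\mathbb Z}$. Its fixed point is an orbit, and this orbit determines $(j_n)$. Taking the $j_n$ independent and uniform gives $h_{\rm top}\ge\log(k/4)$. By Theorem B, a measure of maximal relative entropy exists.

**Good points.** Let $\mu$ be an ergodic such measure. Consider
$$\Delta=\log\frac{7k}{\|Df|E^u\|}+\log\big(7k\,\|Df|E^s\|\big).$$
Both terms are nonnegative, and (F1) gives $\int\Delta\,d\mu\le2\log28<7$. By the maximal inequality for $F^{\pm1}$, the set
$$X=\Big\{p:\sum_{|j|\le n}\Delta(F^jp)\le100(n+1)\text{ for all }n\ge0\Big\}$$
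has measure at least $1-14/50>1/2$.

For two such measures, the relative product therefore gives positive mass to pairs of points of $X$. By Theorem C, it suffices to show that $x\to x'$ whenever $p=(\omega,x)$ and $p'=(\omega,x')$ lie in $X$.

For $p\in X$, $n\in\mathbb Z$ and $j\ge0$,
$$\|Df^j|E^s(F^np)\|,\ \|Df^{-j}|E^u(F^np)\|\le(7k)^{-j}e^{100(|n|+j+1)}.\tag{18}$$
Take $\alpha=1$ and $\chi=1600$, so that $\varepsilon=200$. For $|n|\le5$, (18) has three consequences:

- $|g'(t_n)|\ge k/C$;
- $E^u(F^np)$ is within $O(1/k)$ of the horizontal, and $E^s(F^np)$ is within $O(1/k)$ of the vertical;
- as $k\to\infty$, $V_{F^np}$ converges uniformly to $\mathbb R^2$ with the coordinate projections and the maximum norm.

By area preservation, $\log\sin\angle(E^s,E^u)$ changes by at most $\Delta$ in one step. Together with (18), this gives $\mathcal K(F^np)\le Ce^{200|n|}$ for all $n$.

**A connecting orbit.** Put $s_n=t_n$ for $n<0$ and $s_n=t'_n$ for $n\ge0$. Then (17) can fail only at $n=-1,0$.

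Move $s_{-1}$ and $s_0$ by $O(1/k)$, so that the changes in $g(s_n)$ cancel these two errors. The new errors are $O(1/k)$, and they occur only for $-2\le n\le1$. Repeat this correction once, moving those four terms by $O(k^{-2})$.

Now $w_n=(s_n,s_{n-1})$ is a pseudo-orbit with errors $O(k^{-2})$, confined to $-3\le n\le2$. It equals $x_n$ for $n\le-3$ and $x'_n$ for $n\ge3$.

Use $V_n=V_{F^np}$ for $n<0$ and $V_n=V_{F^np'}$ for $n\ge0$, and let $B_n=Df(w_n)$. For $|n|\ge3$, the map $B_n$ is hyperbolic by (3). For $|n|\le2$, write $B_n(v_1,v_2)=(v_1',v_1)$. Then $|v_1|\le C(|v_1'|+|v_2|)/k$. So (2) holds for large $k$, by the convergence of the split spaces.

Take $\rho_n=k^{-3/2}e^{-\kappa|n|}$. Both $\|DR_n\|$ and $\|R_n(0)\|/\rho_n$ are $O(k^{-1/2})$, uniformly in $n$. So Lemma 2 applies. As in Lemma 3(a), the shadowing orbit gives a connecting point, and $x\to x'$.

Hence there is exactly one ergodic measure of maximal relative entropy. By (F2), it is the only measure of maximal relative entropy. ∎
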